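\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sW}{\mathsf W}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1.}\ }
\newcommand{\topic}[1]{\par\smallskip\noindent\emph{#1.}\ }

\begin{document}

\title[Ergodicity for a fractional Hartree equation]{Ergodicity of the Gibbs Measure for a Fractional Hartree Equation on the Two-Dimensional Torus}
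\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gibbs measure of a defocusing Hartree equation on $\T^2$, with dispersion $(1-\Delta)^{\alpha/2}$, is ergodic once the renormalised mass is fixed. The equation is Hamiltonian, with no noise, damping or external reservoir. The result holds for trigonometric polynomial interactions of any positive strength, and for all but countably many $\alpha$ in a short interval $(1,\alpha_0]$. The proof shows that the high frequencies of a typical sample, acting through the Wick square, conceal a weak random external potential.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction \& Statement of Results}

The ergodic hypothesis asserts that the time averages of an isolated Hamiltonian system are given by its equilibrium ensemble. For Hamiltonian PDE on a torus, the ensembles are the Gibbs measures of Lebowitz--Rose--Speer \cite{LRS} and McKean--Vaninsky \cite{MV}. Following Bourgain \cite{B94}, they have been proved invariant for many equations. Whether such a measure is ergodic, once the evident conserved quantities are fixed, has remained open, and we know of no nonlinear wave or Schr\"odinger equation on a compact domain for which this has been proved. The difficulty is that the linear flow is almost periodic and no waves escape to infinity. This paper gives a family of equations for which the hypothesis is true.

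We consider the fractional Hartree equation
\begin{equation}\label{eq:H}
 i\partial_tu=(1-\Delta)^{\alpha/2}u+(W*|u|^2)u,\qquad x\in\T^2,
\end{equation}
where $W$ is a real, even trigonometric polynomial such that
\begin{equation}\label{eq:W}
 \widehat W\ge0,\qquad \widehat W(0)=0,\qquad \widehat W(e_1)>0,\qquad \widehat W(e_2)>0.
\end{equation}
An example is $W=\lambda(\cos x_1+\cos x_2)$ with any $\lambda>0$. Let $\gamma$ be the law of
\[
 u=\sum_{k\in\Z^2}u_ke^{ik\cdot x},\qquad u_k=\langle k\rangle^{-\alpha/2}g_k,
\]
where the $g_k$ are independent standard complex Gaussians. For $1<\alpha\le2$, a typical sample lies in $H^{-1/2}$ but not in $L^2$. The Wick square of $u$ nevertheless exists, so that $W*|u|^2$ and the renormalised mass
\[
 \cM(u)=\sum_{k}\big(|u_k|^2-\langle k\rangle^{-\alpha}\big)
\]
are defined almost surely. The Gibbs measure is
\begin{equation}\label{eq:gibbs}
 \mu(du)=Z^{-1}\exp\Big(-\frac12\int_{\T^2}(W*|u|^2)|u|^2\Big)\gamma(du).
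\end{equation}
A change of temperature amounts to multiplying $W$ by a positive constant. In Section~\ref{sec:enh} we construct the flow $\Phi_t$ of \eqref{eq:H}, $\mu$-almost everywhere, as the limit of its Galerkin approximations. It preserves both $\mu$ and $\cM$. Our first result is that $\cM$ is the only measurable conserved quantity.

\begin{theorem}[Ergodicity at Fixed Mass]\label{thm:main}
There is a countable set $\mathcal N\subset\R$ such that the following holds for every $\alpha\in(1,1+10^{-4}]\setminus\mathcal N$ and every $W$ satisfying \eqref{eq:W}. If $A$ is a Borel set with $\mu(A\,\triangle\,\Phi_t^{-1}A)=0$ for all $t$, then $A$ agrees, up to a null set, with an event in $\sigma(\cM)$. Thus, for every $F\in L^1(\mu)$ and $\mu$-almost every $u$,
\begin{equation}\label{eq:birkhoff}
 \lim_{T\to\infty}\frac1T\int_0^TF(\Phi_tu)\,dt=\E_\mu[F\mid\cM](u).
\end{equation}
\end{theorem}

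The starting point is an observation of Heydecker \cite{Hey} on the Wick-ordered wave equation. A high-frequency perturbation of the data can be negligible in the phase space and still shift the Wick square, which the remaining modes feel as a change of mass. In \cite{Hey} the shift is a constant, and the perturbation is added by hand. Here we use shifts which depend on space and time, and which are so weak that the Gibbs measure produces them by itself.

To state this, let $\cV$ be the space of real trigonometric polynomials whose frequencies lie in the support of $\widehat W$. For $\zeta:\R\to\cV$, let $\Phi^\zeta_t$ be the flow of \eqref{eq:H} with $W*|u|^2$ replaced by $W*|u|^2+\zeta(t)$. Fix $\tau>0$ and a pulse $\zeta_0\in C_c^\infty((0,\tau);\cV)$, and set
\begin{equation}\label{eq:forcing}
 \zeta^\sigma(t)=\eta\sum_{i=0}^{n-1}\sigma_i\,\zeta_0(t-i\tau),\qquad \sigma\in\R^n.
\end{equation}

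\begin{theorem}[Invisibility of Weak Random Forcing]\label{thm:inv}
Let $\alpha\in(1,1+10^{-4}]$. Let $u\sim\mu$, and let $\sigma$ be uniform on $\{\pm1\}^n$ and independent of $u$. Then, for every bounded Lipschitz function $\Theta$ on $H^{-1}\times H^{-1}$,
\[
 \lim_{n\to\infty}\ \sup_{0<\eta\le n^{-1/2}}\ \sup_{0\le t\le n\tau}
 \big|\E\,\Theta(u,\Phi_t^{\zeta^\sigma}u)-\E\,\Theta(u,\Phi_tu)\big|=0.
\]
\end{theorem}

The scale $\eta=n^{-1/2}$ is the one at which $n$ random pulses add up to a displacement of order one. Theorem~\ref{thm:inv} therefore says that an invariant set must withstand a diffusion. We deduce that it is invariant under the special unitary group of every finite set of modes, and Theorem~\ref{thm:main} follows. As a consequence, almost periodic solutions have Gibbs measure zero however weak the interaction; see Theorem~\ref{thm:dense}.

The restriction on $\alpha$ has the following heuristic origin. The modes of frequency $N$ exert a random potential with spectral density $N^{-3(\alpha-1)}$, and their density is transported almost freely for a time $N^{1-\alpha/2}$. For $\alpha$ near $1$, they thus act as a heat bath long before the potential disturbs them. We have not optimised the number $10^{-4}$, but the method needs this separation of scales. It does not reach $\alpha=2$ or local nonlinearities, for which the problem remains open, and we do not prove mixing.

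\subsection{Literature Review and Discussion}

\topic{Gibbs Dynamics}
Invariant Gibbs measures for Hartree equations go back to Bourgain \cite{B97}, and arise as mean-field limits of Bose gases \cite{LNR,FKSS}. Fractional dispersion is treated in \cite{ST}. Invariance gives Poincar\'e recurrence and the existence of the limit \eqref{eq:birkhoff}, but does not identify the limit.

\topic{Ergodicity with a Reservoir}
The ergodic theorems for wave equations known to us use an infinite volume or an external noise. In infinite volume, we mention harmonic systems \cite{LL} and the sinh-Gordon equation on the line \cite{McK}. For damped equations driven by noise, see \cite{Tol}. The closest work in spirit is that of Jak\v si\'c--Pillet \cite{JP}, who proved ergodicity for a finite system coupled to a free field with absolutely continuous spectrum. In \eqref{eq:H} the linear spectrum is discrete. Each frequency scale imitates a reservoir only for a finite time, and it is coupled quadratically to the rest.

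\topic{Invariant Tori and Cascades}
KAM theory produces quasi-periodic and almost periodic solutions of nonlinear Schr\"odinger equations; see \cite{KP} and, for recent work, \cite{BP}. In the opposite direction, solutions of the cubic equation on $\T^2$ with large Sobolev growth were constructed in \cite{CKSTT}, and solutions with unbounded growth in the recent preprint \cite{Chen}. These results concern special solutions, and do not describe the orbit of a Gibbs-typical datum.

\topic{Origin of the Tools}
Besides the mass shift, we take from \cite{Hey} the factorisation of the solution map through enhanced data; related shifts appear in the support theorem of \cite{HS}. Proposition~\ref{prop:replace} is a relative of the Wishart--GOE transition \cite{BDER}, and is proved by the Malliavin--Stein method, compare \cite{NPS}. Lemma~\ref{lem:adaptive} combines the second moment method of \cite{IS} with a completion argument of the kind used for adaptive Gaussian mechanisms \cite{STh}. Formula \eqref{eq:work} is the identity behind \cite{Jar}. That stability under perturbations implies a KMS condition is an idea of \cite{HKT,AGGL}, and our passage from weak noise to a Dirichlet form is modelled on \cite{CKRZ}. The separation of transitions by their frequencies is standard in bilinear control \cite{CMSB}.

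\section{Preliminaries}

\subsection{Preliminaries on the Linear Equation}
Throughout, $\eps=\alpha-1\in(0,10^{-4}]$, and constants may depend on $\alpha$ and $W$. We give $\T^2=(\R/2\pi\Z)^2$ its normalised measure, and write $\langle u,v\rangle=\int\bar uv$. Put $\omega=(1-\Delta)^{\alpha/2}$, with symbol $\omega_k=\langle k\rangle^\alpha$. We write $P_M$ for the projection onto the modes $|k|\le M$, and $P_S$ for the projection onto a set $S$ of modes.

Let $\cJ$ be the support of $\widehat W$, and $J=\max_{\cJ}|j|$. The space $\cV$ carries the $L^2$ inner product $(\cdot,\cdot)$ and norm $|\cdot|$. Convolution with $W$ is a positive definite operator $\sW$ on $\cV$. Elements of $\cV$ act on functions by multiplication. An operator has \emph{bandwidth} $b$ if its Fourier matrix vanishes for $|k-k'|>b$.

For an operator $B$, let $B_t=e^{it\omega}Be^{-it\omega}$. The functions $\Omega_j(k)=\omega_{k+j}-\omega_k$ satisfy $|\nabla^p\Omega_j(k)|\le C_{j,p}\langle k\rangle^{\eps-p}$ on $\R^2$. For a Fourier multiplier $b(D)$,
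\begin{equation}\label{eq:symbols}
 \big(e^{ij\cdot x}b(D)\big)_t=e^{ij\cdot x}(e^{it\Omega_j}b)(D),\qquad
 [e^{il\cdot x},e^{ij\cdot x}b(D)]=e^{i(j+l)\cdot x}\big(b(D)-b(D+l)\big).
\end{equation}
For $V\in L^1_{\rm loc}(\R;\cV)$, let $U_V(t,s)$ be the propagator of $i\partial_tu=(\omega+V(t))u$, and set
\[
 U_V(t)=U_V(t,0),\qquad A_V(t,\phi)=U_V(t)^*\phi\,U_V(t),\qquad \phi\in\cV.
\]
We write formulas for positive times. They all hold, with the obvious changes, for negative times.

\begin{lemma}\label{lem:linear}
For $|r|\le1$ we have $\|U_V(t,s)\|_{H^r\to H^r}\le C(1+\|V\|_{L^1(s,t)})^{|r|}$. Moreover, for $T\ge1$, $|s|,|t|\le T$, $p\in\{0,1,2\}$ and unit vectors $\phi,\phi',\phi''\in\cV$,
\begin{equation}\label{eq:comm}
 \|[\phi',\partial_t^p\phi_t]\|_{H^{-1/2}\to L^2}\le CT,\qquad
 \|[\phi'',[\phi'_s,\phi_t]]\|_{H^{-1/2}\to H^{1/2}}\le CT|t-s|.
\end{equation}
The second operator is continuous in $(s,t)$ for the norm shown.
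\end{lemma}

\begin{proof}
The propagator is unitary, and $\frac d{dt}\|u\|_{H^1}\le C|V|\|u\|_{L^2}$. This gives the case $r=1$, and the others follow by duality and interpolation.

By \eqref{eq:symbols}, a commutator with $e^{il\cdot x}$ takes a finite difference of the symbol. The gradient of $\Omega_j^pe^{it\Omega_j}$ is $O(T\langle k\rangle^{3\eps-1})$, which proves the first bound. The symbols occurring in $[\phi'_s,\phi_t]=[\phi',\phi_{t-s}]_s$ are
\[
 e^{is\Omega_{j+l}(k)}\big(e^{i(t-s)\Omega_j(k)}-e^{i(t-s)\Omega_j(k+l)}\big),
\]
with gradient $O(T|t-s|\langle k\rangle^{2\eps-2})$. Since $2\eps-2<-1$, this gives the second bound and the continuity.
\end{proof}

Differentiating $U_V(s)^*B_{t-s}U_V(s)$ in $s$ gives
\begin{equation}\label{eq:duhamel}
 U_V(t)^*BU_V(t)=B_t+\int_0^tU_V(s)^*\,i[V(s),B_{t-s}]\,U_V(s)\,ds.
\end{equation}
Iteration gives the Dyson series $A_V(t,\phi)=\sum_{p\ge0}A^{(p)}$, where
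\begin{equation}\label{eq:dyson}
 A^{(p)}=i^p\int_{0<s_1<\dots<s_p<t}[V(s_1)_{s_1},[\cdots,[V(s_p)_{s_p},\phi_t]\cdots]]\,ds.
\end{equation}
For $|\phi|\le1$, this operator has bandwidth $(p+1)J$ and norm at most $C(C\|V\|_{L^1})^p/p!$.

\subsection{Preliminaries on Gaussian Vectors}
We need a central limit theorem in total variation, with polynomial dependence on the dimension.

\begin{lemma}[Normal approximation of quadratic forms]\label{lem:clt}
Let $g=(g',g'')$ be a real standard Gaussian vector, and let $P',P''$ be the projections onto the two groups of coordinates. Let $B_1,\dots,B_m$ be symmetric matrices such that the variables $F_i=\langle g,B_ig\rangle-\tr B_i$ are orthonormal in $L^2$, and
\[
 \|B_i\|_\op\le\kappa,\qquad \|B_iP''\|_\HS\le\kappa,\qquad\kappa\le1.
\]
If $Z$ is a standard Gaussian in $\R^m$ independent of $g''$, then the laws of $(F,g'')$ and $(Z,g'')$ are within $Cm^3\kappa$ in total variation, where $C$ is absolute.
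\end{lemma}

\begin{proof}
Let $\nabla'$ be the gradient in $g'$, and $\delta X=\langle g',X\rangle-\operatorname{div}'X$ its adjoint. Put
\[
 \Sigma_{ij}=\langle\nabla'F_i,\nabla'F_j\rangle=4\langle g,B_iP'B_jg\rangle.
\]
We have $2\tr B_iB_j=\delta_{ij}$, $|\tr B_iP''B_j|\le\kappa^2$ and $\|B_iP'B_j\|_\HS\le\kappa$. Also $\delta\nabla'F_j=2(\langle g,P'B_jg\rangle-\tr P'B_j)$. Hence
\begin{equation}\label{eq:three}
 \|\Sigma_{ij}-2\delta_{ij}\|_{L^2}+\|\nabla'\Sigma_{ij}\|_{L^2}+\|\delta\nabla'F_j-2F_j\|_{L^2}\le C\kappa.
\end{equation}
Let $\chi=\chi_0(\|\Sigma-2I\|_\HS^2)$, where $\chi_0$ is a smooth cutoff equal to $1$ near $0$ and vanishing on $[1,\infty)$. Then $Q=\chi\Sigma^{-1}$ is a bounded Lipschitz function of $\Sigma$, and $\|Q-\frac12\chi I\|_\HS\le C\|\Sigma-2I\|_\HS$, with absolute constants. The fields $X_i=\sum_jQ_{ij}\nabla'F_j$ satisfy $\langle\nabla'F_l,X_i\rangle=\chi\delta_{il}$ and
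\[
 \delta X_i=\sum_j\big(Q_{ij}\,\delta\nabla'F_j-\langle\nabla'Q_{ij},\nabla'F_j\rangle\big).
\]
By \eqref{eq:three}, $\E|\delta X_i-\chi F_i|\le Cm^2\kappa$ and $\E(1-\chi)\le Cm\kappa$.

Let $h(x,g'')$ be smooth and compactly supported, with $|h|\le1$. Let $O_t$ be the Ornstein--Uhlenbeck semigroup in $x$, and $v=-\int_0^\infty\nabla_xO_th\,dt$. Then $\operatorname{div}_xv-x\cdot v=h-\bar h$, where $\bar h$ is the Gaussian average of $h$ in $x$. The bound $|\nabla_xO_th|\le(e^{2t}-1)^{-1/2}$ gives $|v|\le\pi/2$. Integrating by parts in $g'$,
\[
 \big|\E\big[\chi\,(h(F,g'')-\bar h(g''))\big]\big|
 =\Big|\sum_i\E\big[v_i(F,g'')(\delta X_i-\chi F_i)\big]\Big|\le Cm^3\kappa.\qedhere
\]
\end{proof}

The next lemma says that Gaussian noise hides a weak random signal, even when each measurement is chosen in terms of the previous ones.

\begin{lemma}[Adaptive measurements]\label{lem:adaptive}
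Let $\Gamma$ be a standard Gaussian vector in a Euclidean space $\HH$. For $\sigma\in\R^n$, let $\PP_\sigma$ be the law of the vector $y\in\R^m$ defined recursively by
\[
 y_i=b_i+\langle a_i,\Gamma\rangle+z_i\cdot\sigma.
\]
Here $z_i\in\R^n$ is fixed, while $b_i\in\R$ and $a_i\in\HH$ are measurable functions of $y_1,\dots,y_{i-1}$. Suppose that, for every $y$, the $a_i$ are linearly independent and
\[
 \Big|\sum_i\lambda_iz_i\Big|^2\le\kappa\Big|\sum_i\lambda_ia_i\Big|^2\qquad\text{for all }\lambda\in\R^m.
\]
Then $2^{-n}\sum_{\sigma\in\{\pm1\}^n}\PP_\sigma$ and $\PP_0$ are within $(e^{n\kappa^2/2}-1)^{1/2}$ in total variation.
\end{lemma}

\begin{proof}
By the Gram--Schmidt procedure, $a_i=\sum_{l\le i}L_{il}e_l$ with orthonormal $e_l$, where $e_i$ and the $i$th row of $L$ depend only on $y_1,\dots,y_{i-1}$. Put $\xi_i=\langle e_i,\Gamma\rangle$. By induction, given $\xi_1,\dots,\xi_{i-1}$, the component of $\Gamma$ orthogonal to $e_1,\dots,e_{i-1}$ is a standard Gaussian. So the $\xi_i$ are independent standard Gaussians.

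Let $Z$ be the matrix with rows $z_i$, and $R=L^{-1}Z$. The triangular change of variables $x=L^{-1}(y-b)$ is a bijection which does not depend on $\sigma$, and $x=\xi+R\sigma$. The $i$th row of $R$ depends only on $x_1,\dots,x_{i-1}$, and the hypothesis gives $R^TR\le\kappa I$. We append one more observation
\[
 x'=\xi'+(\kappa I-R^TR)^{1/2}\sigma,
\]
with $\xi'$ an independent standard Gaussian. The likelihood ratio of $(x,x')$ against the case $\sigma=0$ is then $\mathcal L_\sigma=\exp(\sigma\cdot S-\kappa|\sigma|^2/2)$, for a function $S$ of $(x,x')$. Since $\E_0\mathcal L_{\sigma+\sigma'}=1$, we find $\E_0[\mathcal L_\sigma\mathcal L_{\sigma'}]=e^{\kappa\sigma\cdot\sigma'}$. The averaged likelihood ratio therefore has second moment $(\cosh\kappa)^n\le e^{n\kappa^2/2}$, and the Cauchy--Schwarz inequality concludes.
\end{proof}

\section{Enhanced data and reconstruction}\label{sec:enh}

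Write $q_M(B)=\langle P_Mu,BP_Mu\rangle$. Limits in $M$ are taken along powers of two. The \emph{enhanced data} of $u$ consist of $u$, the path $r_1:\R\to\cV$, and the bilinear forms $r_2(s,t)$ on $\cV$, given by
\[
 (\phi,r_1(t))=\lim_Mq_M(\phi_t),\qquad r_2(s,t)[\phi',\phi]=\lim_Mq_M(i[\phi'_s,\phi_t]).
\]
Note that $r_2(0,0)=0$. We put $\rho(u)=r_1(0)$, which is the projection of the Wick square onto $\cV$. Thus $W*|u|^2$ means $\sW\rho(u)$, and the density in \eqref{eq:gibbs} is $Z^{-1}e^{-\cR(\rho)}$ with $\cR(\rho)=\frac12(\rho,\sW\rho)$. In particular, $\mu$ and $\gamma$ are equivalent and $\mu\le C\gamma$. For $T\ge1$, set
\[
 Y_T=1+\|u\|_{H^{-1/2}}^2+\sup_{|t|\le T}|r_1(t)|+\sup_{|s|,|t|\le T}|r_2(s,t)|.
\]

\begin{proposition}[Enhanced Data]\label{prop:enh}
Almost surely, the limits above exist locally uniformly in time. Moreover, $\|Y_T\|_{L^p(\gamma)}\le Cp\,T^{1/2}$ for $p\ge4$. In particular, $\E_\mu e^{cY_1}<\infty$ for some $c>0$.
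\end{proposition}

\begin{proof}
The mean of $q_M(\phi_t)$ is zero. The mean of $q_M([\phi'_s,\phi_t])$ is $\tr([P_M\omega^{-1},\phi']_s\,\phi_t)$. The entries of $[\omega^{-1},\phi']$ are $O(\langle k\rangle^{-2-\eps})$, and the cutoff adds $O(M)$ entries of size $M^{-1-\eps}$. Hence $[P_M\omega^{-1},\phi']$ converges in trace norm, and the means converge uniformly.

Let $B(s,t)$ be either $\phi_t$ or $i[\phi'_s,\phi_t]$, and let $F$ be the centred part of $q_{2M}(B)-q_M(B)$. It is a quadratic form in $(g_k)$ with $O(M^2)$ coefficients of size $O(M^{-1-\eps})$, and a time derivative costs a factor $M^\eps$. By hypercontractivity, $\|F\|_{L^p}\le p\|F\|_{L^2}$ in the second Wiener chaos \cite[Theorem 5.10]{Jan}. So $F$ and $M^{-\eps}\nabla_{s,t}F$ have $L^p(\gamma)$ norm at most $CpM^{-\eps}$ at each point. The Sobolev inequality on squares of side $M^{-\eps}$ gives
\[
 \Big\|\sup_{|s|,|t|\le T}|F|\Big\|_{L^p}\le Cp\,(TM^\eps)^{2/p}M^{-\eps}\le Cp\,T^{1/2}M^{-\eps/2},
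\]
which is summable over dyadic $M$. Finally, $\|u\|^2_{H^{-1/2}}=\sum\langle k\rangle^{-2-\eps}|g_k|^2$ has $L^p$ norm at most $Cp$.
\end{proof}

From the enhanced data we reconstruct the density of the wave $u(r)=U_V(r)u$, for every potential $V$ at once. Applying \eqref{eq:duhamel} twice and using \eqref{eq:comm}, the limit $(\phi,\rho[u,V](t))=\lim_Mq_M(A_V(t,\phi))$ exists and equals
\begin{equation}\label{eq:recon}
\begin{split}
 (\phi,\rho[u,V](t))={}&(\phi,r_1(t))+\int_0^tr_2(s,t)[V(s),\phi]\,ds\\
 &-\int_0^t\!\!\int_0^s\big\langle u(r),[V(r),[V(s)_{s-r},\phi_{t-r}]]\,u(r)\big\rangle\,dr\,ds.
\end{split}
\end{equation}
The convergence is uniform for $t\le T$ and $V$ in bounded subsets of $L^2(0,T)$, and for such $V$ the paths $\rho[u,V]$ are equicontinuous. The value at time $t$ depends only on $V|_{[0,t)}$. The Hartree equation with external potential $\zeta$ now becomes
\begin{equation}\label{eq:fixed}
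 V=\sW\rho[u,V]+\zeta,\qquad \Phi^\zeta_tu=U_V(t)u.
\end{equation}

\begin{lemma}[Stability of the reconstruction]\label{lem:stab}
Let $T,\Lambda\ge1$ and $t\le T$, and let $V,V'$ have norm at most $\Lambda$ in $L^2(0,t)$. Write $\delta V=V-V'$ and $\delta\rho=\rho[u,V]-\rho[u,V']$. Then $|\rho[u,V](t)|\le CT^4Y_T\Lambda^3$, and
\begin{equation}\label{eq:lip}
 |\delta\rho(t)|\le\int_0^t\Big(|r_2(s,t)|+CT^2Y_T\big(\Lambda^2(t-s)+\Lambda^4(t-s)^2\big)\Big)|\delta V(s)|\,ds.
\end{equation}
If in addition $|\delta V|\le|\sW\delta\rho|+e$ on $(0,t)$ for a function $e\ge0$, then
\begin{equation}\label{eq:gron}
 \int_0^t|\delta V|\le\exp\big(t(\Lambda^2+C_1T^2Y_T)\big)\int_0^te.
\end{equation}
\end{lemma}

\begin{proof}
Since $\|V\|_{L^1}\le T^{1/2}\Lambda$, Lemma~\ref{lem:linear} and Duhamel's formula give
\begin{equation}\label{eq:du}
 \|U_V(r)u\|_{H^{-1/2}}^2\le CT^{1/2}\Lambda Y_T,\qquad
 \|(U_V-U_{V'})(r)u\|_{H^{-1/2}}\le CT^{1/2}\Lambda Y_T^{1/2}\int_0^r|\delta V|.
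\end{equation}
The first claim follows from \eqref{eq:recon} and \eqref{eq:comm}. For \eqref{eq:lip}, we take differences in the last term of \eqref{eq:recon}. If the difference falls on $V(s)$ or $V(r)$, we get at most $CT^2Y_T\Lambda^2\int_0^t(t-s)|\delta V(s)|\,ds$. If it falls on $u(r)$, we use \eqref{eq:du} and
\[
 \iint_{r'<r<s<t}(t-s)|V(r)||V(s)|\,dr\,ds\le\Lambda^2(t-r')^2.
\]
This proves \eqref{eq:lip}. Its kernel is at most $CT^2Y_Te^{\Lambda^2(t-s)}$. So $E(t)=\int_0^te^{\Lambda^2(t-s)}|\delta V(s)|\,ds$ satisfies $E'\le(\Lambda^2+C_1T^2Y_T)E+e$, and \eqref{eq:gron} follows.
\end{proof}

\begin{proposition}[Forced Gibbs Dynamics]\label{prop:flow}
Let $\zeta\in C^\infty(\R;\cV)$ with $\zeta(0)=0$. For almost every $u$, equation \eqref{eq:fixed} has a unique solution $V\in C(\R;\cV)$. For each $t$, the law of $\Phi_t^\zeta u$ is absolutely continuous with respect to $\mu$, and almost surely
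\[
 \rho(\Phi^\zeta_tu)=\rho[u,V](t),\qquad \cM(\Phi_t^\zeta u)=\cM(u).
\]
If also $\zeta(t)=0$, then $\Phi^\zeta_{t+s}=\Phi_s^{\zeta(t+\cdot)}\circ\Phi^\zeta_t$ almost surely for each $s$, and the density $D$ of $(\Phi_t^\zeta)_\#\mu$ with respect to $\mu$ is given by
\begin{equation}\label{eq:work}
 D(\Phi^\zeta_tu)=\exp\int_0^t\big(\dot\zeta(s),\rho[u,V](s)\big)\,ds.
\end{equation}
In particular $\Phi_t=\Phi^0_t$ preserves $\mu$. For $\zeta=0$ we have $\E_\mu\exp(c\|V\|^2_{L^2(-1,1)})<\infty$.
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{eq:gron}. For existence we use the Galerkin system
\[
 i\partial_tu=\omega u+P_M(V_MP_Mu),\qquad V_M=\sW\rho_M+\zeta,\qquad \rho_M=\rho(P_Mu),
\]
with data distributed by $\mu_M\propto e^{-\cR(\rho_M)}\gamma$. These measures converge to $\mu$ in total variation. They satisfy $\mu_M\le C\gamma$ and, as $\sW$ is positive definite, $\int e^{c|\rho_M|^2}d\mu_M\le C$.

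\step{1. Entropy Bound}
The time derivative of $q_M(\omega)+\cR(\rho_M)+(\zeta,\rho_M)$ is $(\dot\zeta,\rho_M)$. By Liouville's theorem, the law at time $t$ has a density with respect to $\mu_M$ whose value along the trajectory is
\[
 \exp\Big(\int_0^t(\dot\zeta,\rho_M)\,ds-(\zeta(t),\rho_M(t))\Big).
\]
Put $m^2=\sup_{|t|\le T}\E|\rho_M(t)|^2$, which is finite because $\|P_Mu\|_{L^2}$ is conserved. The relative entropy at times $|t|\le T$ is then at most $C_{\zeta,T}\,m$. The entropy inequality gives $cm^2\le C+C_{\zeta,T}\,m$. So $m$ and the entropies are bounded uniformly in $M$, and $\|V_M\|_{L^2(-T,T)}$ is tight.

\step{2. Convergence}
We have $(\phi,\rho_M(t))=\langle u(0),A_Mu(0)\rangle$, where $A_M$ is given by the Dyson series with $\phi$ and $V_M(s)$ compressed by $P_M$. The $p$th term of $A_M-P_MA_{V_M}(t,\phi)P_M$ involves only the modes $M-(p+1)J\le|k|\le M$. The expected mass of these modes is at most $C(p+1)M^{-\eps}$. Summing over $p$, and using the uniform convergence in \eqref{eq:recon}, we find
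\[
 V_M-\sW\rho[u,V_M]-\zeta\to0\qquad\text{in }C([-T,T]),\text{ in probability}.
\]
By Lemma~\ref{lem:stab}, $V_M$ is Cauchy in probability in $C([-T,T])$, and its limit solves \eqref{eq:fixed}. By Duhamel's formula, the Galerkin solutions converge to $U_V(t)u$ in $H^{-1/2}$, in probability.

\step{3. Passage to the Limit}
By Step 1, the laws of the Galerkin solutions $u^M(t)$ are uniformly absolutely continuous with respect to $\gamma$. Lusin's theorem then shows that $F_M(u^M(t))\to F(\Phi_t^\zeta u)$ in probability whenever $F_M\to F$ in $\gamma$-probability. We apply this to $\rho_M$, to $\cM$, and to the Galerkin flow restarted at time $t$, which gives the three identities. The densities converge in probability, by Step 2 for the backward flow, and are uniformly integrable. This gives \eqref{eq:work}. The last claim follows from invariance and Jensen's inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

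In this section we assume Theorem~\ref{thm:inv}, which is proved independently in Section~\ref{sec:inv}. Let $f=1_A$ be the indicator of an invariant set, and $\nu=f\mu$. Norms $\|\cdot\|_p$ are those of $L^p(\mu)$.

A \emph{test function} is a function $\varphi(u)=F(P_mu,\rho(u))$, where $F$ is smooth and bounded together with its derivatives. It is \emph{cylindrical} if $F$ does not depend on its second argument. For an operator $B$ of finite bandwidth, let
\[
 X_B=-i\sum_k\Big((Bu)_k\,\partial_{u_k}-\overline{(B^*u)_k}\;\partial_{\bar u_k}\Big),
\]
acting on the first argument of $F$ only. This is complex linear in $B$. For self-adjoint $B$ it is the derivative along $-iBu$.

\subsection{Response to One Pulse}
Fix a unit vector $\phi\in\cV$, a test function $\varphi$, and $0\le\beta\in C_c^\infty(0,1)$ with $\int\beta=1$. Put $\beta_\tau=\tau^{-1}\beta(\cdot/\tau)$ and $\Psi_\pm=\Phi_\tau^{\pm\eta\beta_\tau\phi}$. Let $D_\pm$ be the density of $(\Psi_\pm)_\#\mu$, and define
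\[
 \overline D=\frac{D_++D_-}2,\qquad
 \Delta_\eta=\frac{D_+\,\varphi\circ\Psi_+^{-1}-D_-\,\varphi\circ\Psi_-^{-1}}{2\eta},\qquad
 \Xi_\tau=\int_0^\tau\dot\beta_\tau(t)\,(\phi,\rho\circ\Phi_{t-\tau})\,dt.
\]

\begin{lemma}\label{lem:pulse}
There are $\tau_0>0$ and $K\in L^8(\mu)$ such that, for $\tau\le\tau_0$, for $\eta$ small in terms of $\tau$, and with $G=\{K\le\eta^{-1/4}\}$:
\begin{enumerate}[label=\roman*)]
\item $\|\overline D-1\|_1\le C_\tau\eta^2$;
\item $|\Delta_\eta|\le C_\tau K$ on $G$, and $\|\Delta_\eta1_{G^c}\|_1\le C_\tau\eta$;
\item $\lim_{\tau\to0}\limsup_{\eta\to0}\|\Delta_\eta-\Xi_\tau\,\varphi\circ\Phi_{-\tau}+X_\phi\varphi\|_1=0$;
\item $\|\rho\circ\Phi_t-\rho\|_2^2\le Ct^{3/2}$ for $0\le t\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$, $u(t)$, $\rho(t)$ belong to the unforced solution. Set $Y=Y_1$ and
\[
 \Lambda=2+\|V\|_{L^2(-1,1)},\qquad K=Y^2\Lambda^5\exp\big(\tau_0(\Lambda^2+C_1Y)\big).
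\]
By Propositions~\ref{prop:enh} and~\ref{prop:flow}, $K\in L^8$ if $\tau_0\le1$ is small. Hence $\mu(G^c)\le C\eta^2$.

Let $V^\pm$, $u^\pm(t)$, $\rho^\pm(t)$ belong to the solution on $[-\tau,0]$ with $u^\pm(0)=u$ and external potential $\pm\eta\beta_\tau(t+\tau)\phi$. Thus $\Psi_\pm^{-1}u=u^\pm(-\tau)$. As long as $\|V^\pm\|_{L^2(t,0)}\le\Lambda$, Lemma~\ref{lem:stab} and \eqref{eq:du} give
\begin{equation}\label{eq:resp}
 |\rho^\pm(t)-\rho(t)|\le C\eta K\,o_\tau,\qquad \|u^\pm(t)-u(t)\|_{H^{-1/2}}\le C\eta K.
\end{equation}
Here $o_\tau=\tau+Y^{-1}\sup_{[-\tau,0]^2}|r_2|$ is at most $2$, and tends to $0$ almost surely as $\tau\to0$. On $G$, and for small $\eta$, \eqref{eq:resp} implies $\|V^\pm-V\|_{L^2(t,0)}\le1$. By continuity, \eqref{eq:resp} therefore holds on all of $[-\tau,0]$.

Since $|\Xi_\tau|\le C_\tau K$, formula \eqref{eq:work} now gives
\[
 D_\pm=1\pm\eta\,\Xi_\tau+O_\tau(\eta^2K^2)\qquad\text{on }G.
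\]
As $\overline D$ is a probability density, $\|\overline D-1\|_1=2\|(1-\overline D)_+\|_1\le C_\tau\eta^2+2\mu(G^c)$. This is i). It follows that $\int_{G^c}\overline D\,d\mu\le C_\tau\eta^2$, while on $G$
\begin{equation}\label{eq:Delta}
 \Delta_\eta=\Xi_\tau\,\varphi(u(-\tau))+\frac{\varphi(u^+(-\tau))-\varphi(u^-(-\tau))}{2\eta}+O_\tau(\eta K^2).
\end{equation}
With \eqref{eq:resp}, this proves ii). By Duhamel's formula, on $G$ and in $H^{-1/2}$,
\[
 u^\pm(-\tau)-u(-\tau)=\pm i\eta\int_{-\tau}^0\beta_\tau(s+\tau)\,U_V(-\tau,s)\phi\,u(s)\,ds+O\big(\eta(\tau+\eta)K\big).
\]
The integral tends to $\phi u$ as $\tau\to0$. So the middle term of \eqref{eq:Delta} tends to $-X_\phi\varphi$ when $\eta\to0$ and then $\tau\to0$. It is bounded by $CK$ uniformly, and iii) follows by dominated convergence.

Finally, \eqref{eq:recon} and $\sup_{[0,1]}|V|\le CY\Lambda^3$ give $|\rho(t)-r_1(t)|\le CtK$. Moreover,
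\[
 \E_\gamma|r_1(t)-r_1(0)|^2\le C\sum_k\langle k\rangle^{-2-2\eps}\big(t\langle k\rangle^\eps\big)^{3/2}\le Ct^{3/2}.
\]
This proves iv).
\end{proof}

\subsection{A KMS Identity for Invariant Sets}

\begin{proposition}\label{prop:kms}
For every $\phi\in\cV$ and every test function $\varphi$,
\[
 \lim_{\tau\to0}\int_0^\tau\dot\beta_\tau(t)\,\nu\big(\varphi\cdot(\phi,\rho\circ\Phi_t)\big)\,dt=\nu(X_\phi\varphi).
\]
\end{proposition}

\begin{proof}
We may take $|\phi|=1$. By the invariance of $\nu$, the integral equals $\nu(\Xi_\tau\,\varphi\circ\Phi_{-\tau})$. In view of Lemma~\ref{lem:pulse} iii), it suffices to show that, for each $\tau\le\tau_0$,
\begin{equation}\label{eq:goal}
 \liminf_{\eta\to0}|\nu(\Delta_\eta)|=0.
\end{equation}
Fix $\tau$ and $\theta\in(0,1]$, and take $\eta=(\theta/n)^{1/2}$ with $n$ large. Constants may depend on $\tau$ and $\varphi$, but not on $\theta$ or $n$.

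\step{1. A Killed Markov Chain}
Put $k=\min(1,1/\overline D)$ and
\[
 \mathcal Pg=\tfrac12\big((kg)\circ\Psi_++(kg)\circ\Psi_-\big).
\]
Then $\mathcal P1\le1$, and $\int\mathcal Pg\,d\mu=\int k\overline Dg\,d\mu\le\int g\,d\mu$ for $g\ge0$. By Lemma~\ref{lem:pulse} i), $\|1-\mathcal P1\|_1\le C\eta^2$. Telescoping gives $\|1-\mathcal P^i1\|_1\le C\theta$ for $i\le n$.

Let $\psi:H^{-1}\to[0,1]$ be Lipschitz, and take $\zeta_0=\beta_\tau\phi$ in \eqref{eq:forcing}. By Theorem~\ref{thm:inv} and the invariance of $f$, uniformly in $i\le n$,
\[
 \|\mathcal P^i\psi-\psi\,\mathcal P^i1\|_1\le\E|\psi(\Phi^{\zeta^\sigma}_{i\tau}u)-\psi(u)|
 =\E|\psi(\Phi_{i\tau}u)-\psi(u)|+o(1)\le2\|f-\psi\|_1+o(1).
\]
We choose $\psi$ with $\|f-\psi\|_1\le\theta$. Then, for large $n$,
\begin{equation}\label{eq:close}
 \max_{i\le n}\|\mathcal P^if-f\|_1\le C\theta.
\end{equation}

\step{2. A Dirichlet Form Bound}
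The parallelogram identity and $k^2\overline D\le1$ give
\[
 \|\mathcal Pg\|_2^2+\tfrac14\|(kg)\circ\Psi_+-(kg)\circ\Psi_-\|_2^2\le\|g\|_2^2.
\]
We sum this over $g=\mathcal P^if$ for $i<n$. By \eqref{eq:close}, $\|f\|_2^2-\|\mathcal P^nf\|_2^2\le C\theta=Cn\eta^2$. So, for some $i<n$, the function $h=k\,\mathcal P^if$ satisfies
\[
 0\le h\le1,\qquad\|h-f\|_1\le C\theta,\qquad\|h\circ\Psi_+-h\circ\Psi_-\|_2\le C\eta.
\]

\step{3. Using That $f$ Is an Indicator}
Let $b(x)=3x^2-2x^3$. Then $b(f)=f$, and on $[0,1]$
\[
 |b(x)-b(y)|\le6x(1-x)|x-y|+3|x-y|^2.
\]
Since $h(1-h)\le|h-f|$ and $D_+\le2\overline D$, we have $\|(h(1-h))\circ\Psi_+\|_2^2\le C\theta$. Hence
\[
 \Big|\int b(h)\Delta_\eta\,d\mu\Big|
 =\frac1{2\eta}\Big|\int\big(b(h)\circ\Psi_+-b(h)\circ\Psi_-\big)\varphi\,d\mu\Big|\le C(\theta^{1/2}+\eta).
\]
By Lemma~\ref{lem:pulse} ii), replacing $b(h)$ by $f$ on the left costs at most $C(\theta^{1/2}+\eta)$. Letting $n\to\infty$ and then $\theta\to0$ proves \eqref{eq:goal}.
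\end{proof}

\subsection{Identification of the Invariant Sets}
We first define $\mathcal N$. For $k,k'\in\Z^2$, the function
\[
 \alpha\mapsto\Omega_{e_1}(k)-\Omega_{e_1}(k')=\langle k+e_1\rangle^\alpha-\langle k\rangle^\alpha-\langle k'+e_1\rangle^\alpha+\langle k'\rangle^\alpha
\]
is real analytic. Since $|k+e_1|\ne|k|$, it vanishes identically only if $|k|=|k'|$ and $|k+e_1|=|k'+e_1|$, that is, if $k'=(k_1,\pm k_2)$. Let $\mathcal N$ be the set of zeros of these functions over all other pairs. It is countable, and by symmetry it also serves for $e_2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We divide the argument into three steps. Throughout, $\psi$ is a cylindrical test function.

\step{1. Removal of the Interaction}
Let $G\in C_c^\infty(\cV)$. By the equation, dominated convergence and Lemma~\ref{lem:pulse} iv), in $L^1(\mu)$ as $t\to0$,
\[
 (\psi\,G(\rho))\circ\Phi_t=\psi\,G(\rho)+t\,G(\rho)\,(X_\omega+X_{\sW\rho})\psi+\psi\cdot\big(\nabla G(\rho),\rho\circ\Phi_t-\rho\big)+o(t).
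\]
We integrate against $\nu$ and $\dot\beta_\tau(t)\,dt$. The left side gives zero, by invariance. On the right, we use $\int t\dot\beta_\tau\,dt=-1$, and apply Proposition~\ref{prop:kms} to each component of $\nabla G$. Letting $\tau\to0$,
\[
 \nu\big(G(\rho)(X_\omega+X_{\sW\rho})\psi\big)=\nu\big(X_{\nabla G(\rho)}\psi\big).
\]
Now replace $G$ by $Ge^{\cR}$. The terms containing $\sW\rho$ cancel, leaving
\[
 \E_\gamma\big[f\,G(\rho)X_\omega\psi\big]=\E_\gamma\big[f\,X_{\nabla G(\rho)}\psi\big].
\]
By dominated convergence this extends to affine $G$. Thus
\begin{equation}\label{eq:free}
 \E_\gamma[fX_\omega\psi]=0,\qquad \E_\gamma\big[f\,q(\phi)X_\omega\psi\big]=\E_\gamma[fX_\phi\psi],
\end{equation}
where $q(B)=\lim_Mq_M(B)$.

\step{2. Invariance under Finite Rank Rotations}
The first identity in \eqref{eq:free} shows that $f$ is invariant under the free flow $e^{-it\omega}$. Applying the second to $\psi\circ e^{it\omega}$, we see that it holds with $\phi_t$ in place of $\phi$. By complex linearity, it holds for the operators
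\[
 (e^{ij\cdot x})_t=\sum_ke^{it\Omega_j(k)}E_{k+j,k},\qquad j\in\{e_1,e_2\},
\]
where $E_{k,k'}$ are the matrix units. We average in $t$ against $e^{-it\Omega_j(k)}$, which is legitimate because the series defining $q$ is orthogonal in $L^2(\gamma)$. Since $\alpha\notin\mathcal N$, the second identity in \eqref{eq:free} therefore holds with $\phi$ replaced by either of
\[
 B^1_k=\sum_{k'\in\{(k_1,\pm k_2)\}}E_{k'+e_1,k'},\qquad B^2_k=\sum_{k'\in\{(\pm k_1,k_2)\}}E_{k'+e_2,k'}.
\]
Let $B$ be one of these, take $m$ so large that $B=P_mBP_m$, and put $f_m=\E_\gamma[f\mid P_mu]$. We have $X_\omega q(B)=-X_Bq_m(\omega)$. For $\psi$ a compactly supported smooth function of $P_mu$, both identities together give $\E_\gamma[fX_B\psi]=\E_\gamma[f\psi\,X_Bq_m(\omega)]$. Equivalently, with respect to Lebesgue measure,
\[
 \int f_m\,X_B\big(\psi\,e^{-q_m(\omega)}\big)=0.
\]
As $X_B$ is divergence free, $X_Bf_m=0$ in the sense of distributions.

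Let $\mathfrak g$ be the set of finitely supported matrices $B$ with $X_Bf_m=0$ for all large $m$. It is a complex Lie algebra, and it is closed under adjoints because $f$ is real. On the horizontal axis $B^1_k$ is a single matrix unit, and so is $B^2_k$ on the vertical axis. Taking brackets, $E_{k,0}\in\mathfrak g$ for every $k\ne0$ on the axes. If $k_1\ne0$ and $E_{k,0}\in\mathfrak g$, then $\mathfrak g$ also contains
\[
 [B^2_k,E_{k,0}]=E_{k+e_2,0},\qquad[(B^2_{k-e_2})^*,E_{k,0}]=E_{k-e_2,0}.
\]
So $\mathfrak g$ contains $E_{k,0}$ and $E_{0,k}$ for all $k\ne0$, and hence every finitely supported traceless matrix. Letting $m\to\infty$, we conclude that $f$ is invariant under the special unitary group of the range of $P_n$, for every $n\ge1$.

\step{3. Conclusion}
Put $\cM_n=\sum_{|k|\le n}(|u_k|^2-\omega_k^{-1})$. The special unitary group is transitive on spheres, so $f$ is almost surely a function of $\cM_n$ and $(1-P_n)u$. If $\psi$ depends on $P_mu$ and $n\ge m+2$, independence gives
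\[
 \E_\gamma[f\psi]=\E_\gamma\big[f\,\E_\gamma[\psi\mid\cM_n]\big],\qquad
 \E_\gamma[\psi\mid\cM_n=x]=\frac{\E_\gamma[\psi\,p_n(x-\cM_m)]}{\E_\gamma[p_n(x-\cM_m)]},
\]
where $p_n$ is the density of $\cM_n-\cM_m$. Its characteristic function has modulus
\begin{equation}\label{eq:char}
 \prod_{m<|k|\le n}(1+\xi^2\omega_k^{-2})^{-1/2},
\end{equation}
which is integrable and decreases with $n$. So $p_n$ converges uniformly to the continuous density of $\cM-\cM_m$. Also $\cM_n\to\cM$ almost surely, and the density of $\cM$ is almost surely positive at $\cM$. Hence $\E_\gamma[\psi\mid\cM_n]\to\E_\gamma[\psi\mid\cM]$ almost surely. It follows that $f=\E_\gamma[f\mid\cM]$. Since $\mu$ and $\gamma$ are equivalent, this is the first claim, and \eqref{eq:birkhoff} follows from Birkhoff's theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:inv}}\label{sec:inv}

We work under $\gamma$, with $n$ large. Constants may now depend on $\tau$ and $\zeta_0$. Set
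\[
 T=n\tau=N^{7\eps},\qquad L_\ell=2^\ell N,\qquad d_\ell=\lceil L_\ell^{1/100}\rceil,\qquad\ell\ge0,
\]
where the first relation defines $N$. Since $\eps\le10^{-4}$,
\begin{equation}\label{eq:scales}
 T^{14}\le d_0,\qquad L_\ell^\eps\le d_\ell^{1/100}.
\end{equation}
A potential $V:[0,T]\to\cV$ is \emph{admissible} if it is measurable and $|V|\le2T$.

Let $j(\ell)$ run periodically through $\cJ$. Let $S_\ell$ be the set of lattice points in the axis-parallel square with centre $L_\ell\,j(\ell)^\perp/|j(\ell)|$ and side $L_\ell/50$. These blocks are disjoint and lie in $\{|k|>N/2\}$. Let $S'_\ell$ consist of the points of $S_\ell$ at distance more than $Jd_\ell$ from $\Z^2\setminus S_\ell$.

Let $\HH_\ell$ be the space of Hermitian matrices indexed by $S_\ell$, with the Hilbert--Schmidt inner product. For a self-adjoint operator $A$, put
\begin{equation}\label{eq:al}
 a_\ell(A)=\omega^{-1/2}P_{S_\ell}AP_{S_\ell}\omega^{-1/2}\in\HH_\ell,\qquad\text{so that}\qquad
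 \|a_\ell(A)\|_\HS\le CL_\ell^{-\eps}\|P_{S_\ell}AP_{S_\ell}\|_\op.
\end{equation}

The contribution of the block $S_\ell$ to the Wick square is a quadratic form in $(g_k)_{k\in S_\ell}$. We show that it can be replaced, for all admissible potentials at once, by a linear function of a Gaussian matrix. The error must be exponentially small, because the flow may amplify it exponentially. We then show that the resulting Gaussian shifts of the potential are non-degenerate, and apply Lemma~\ref{lem:adaptive}.

\subsection{Main Estimates}
When $\ell$ is fixed, we write $L,d,S,j$ for $L_\ell,d_\ell,S_\ell,j(\ell)$.

\begin{lemma}\label{lem:lowdim}
There is a subspace $\mathbb V_\ell\subset\HH_\ell$ of dimension at most $Cd^6$ such that
\[
 \|B\|_\op\le Cd^6L^{-1}\|B\|_\HS\qquad\text{for all }B\in\mathbb V_\ell,
\]
and such that $a_\ell(A_V(t,\phi))$ is within $Ce^{-d}$ of $\mathbb V_\ell$ for all admissible $V$, all $t\le T$ and all $|\phi|\le1$.
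\end{lemma}

\begin{proof}
Consider Hermitian matrices $\widetilde A$ on $S$, of bandwidth $Jd$, such that each diagonal $k\mapsto\widetilde A(k+m,k)$ is a polynomial of degree less than $2d^2$ in each variable. Let $\mathbb V_\ell$ be their image under $a_\ell$. The dimension bound is clear.

By Markov's inequality, the gradient of such a polynomial on a rectangle with sides of order $L$ is at most $Cd^4L^{-1}$ times its supremum. So its modulus exceeds half of this supremum on at least $c(L/d^4)^2$ lattice points. The weights $\omega_k$ are comparable on $S$. Hence each entry of $B\in\mathbb V_\ell$ is at most $Cd^4L^{-1}\|B\|_\HS$, and summing over the $O(d^2)$ diagonals gives the norm bound.

For admissible $V$ we have $\|V\|_{L^1}\le2T^2$. By \eqref{eq:scales}, the terms of \eqref{eq:dyson} satisfy
\begin{equation}\label{eq:tail}
 \|A^{(p)}\|_\op\le Ce^{-2p}\qquad\text{for }p\ge d.
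\end{equation}
The sum over $p<d$ has bandwidth $Jd$. Each of its diagonals is a superposition, with total weight at most $Ce^{CT^2}$, of functions
\[
 k\mapsto\exp\Big(i\sum_{r=0}^ps_r\,\Omega_{j_r}(k+m_r)\Big),\qquad p<d,\quad|s_r|\le T,\quad j_r\in\cJ,\quad|m_r|\le Jd.
\]
On the complex polydisc of radius $L/10$ about the centre of $S$, we have $|z_1^2+z_2^2-L^2|<L^2/2$. So $(1+z_1^2+z_2^2)^{\alpha/2}$ is holomorphic there. By Cauchy's estimate, $|\Omega_{j_r}(z+m_r)|\le CL^\eps$ on the polydisc of radius $L/20$. On the latter, each diagonal is therefore holomorphic and bounded by $C\exp(CT^2+CdTL^\eps)\le e^{d^2}$.

The block $S$ lies in the polydisc of radius $L/100$. Truncating the Taylor series at degree $2d^2$ thus makes an error of at most $Ce^{d^2}5^{-2d^2}\le e^{-d^2}$ in each entry. We take the Hermitian part of the resulting matrix, and conclude by \eqref{eq:al} and \eqref{eq:tail}.
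\end{proof}

\begin{proposition}[Gaussian Shifts of the Wick Square]\label{prop:replace}
Let $\ell_*<\infty$, and let $u^\flat$ be obtained from $u$ by deleting the modes in $S'_0,\dots,S'_{\ell_*}$. On an enlarged probability space there is a standard Gaussian vector $\Gamma=(\Gamma_\ell)$ in $\bigoplus_{\ell\le\ell_*}\HH_\ell$, independent of $u^\flat$, with the following property. For a linear form $b[u^\flat,V](t,\cdot)$ on $\cV$ which depends only on $u^\flat$ and $V|_{[0,t)}$, the path $\widetilde\rho[V]$ defined by
\[
 (\phi,\widetilde\rho[V](t))=b[u^\flat,V](t,\phi)+\sum_{\ell\le\ell_*}\tr\big(\Gamma_\ell\,a_\ell(A_V(t,\phi))\big)
\]
satisfies, with probability at least $1-CN^{-1/4}$,
\begin{equation}\label{eq:replace}
 \sup_{V\text{ admissible}}\ \sup_{t\le T}\big|\rho[u,V](t)-\widetilde\rho[V](t)\big|\le e^{-d_0/2}.
\end{equation}
The constant $C$ and the required size of $n$ do not depend on $\ell_*$.
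\end{proposition}

\begin{proof}
Write $g_\ell=(g_k)_{k\in S_\ell}=g_\ell'+g_\ell''$, where $g'_\ell$ is the restriction to $S'_\ell$. Let $F_\ell$ be the orthogonal projection of $g_\ell g_\ell^*-I$ onto $\mathbb V_\ell$. Its coordinates in an orthonormal basis are orthonormal quadratic forms. Since $|S_\ell\setminus S_\ell'|\le CdL$, Lemma~\ref{lem:lowdim} allows us to apply Lemma~\ref{lem:clt}, in real coordinates, with
\[
 m\le Cd^6,\qquad\kappa=Cd^7L^{-1/2},\qquad m^3\kappa\le Cd^{25}L^{-1/2}\le CL^{-1/4}.
\]
A maximal coupling, conditional on $g''_\ell$, gives a standard Gaussian in $\mathbb V_\ell$ which is independent of $g_\ell''$ and equals $F_\ell$ with probability at least $1-CL^{-1/4}$. We define $\Gamma_\ell$ by adding an independent standard Gaussian in $\mathbb V_\ell^\perp$. Doing this independently for each block makes $\Gamma$ independent of $u^\flat$.

Outside an event of probability $CN^{-1/4}$, all the couplings succeed, $\|u\|_{H^{-1}}\le N$, and $|g_\ell|^2+\|\Gamma_\ell\|_\HS\le L_\ell^3$ for all $\ell\le\ell_*$. We work on this good event, with $A=A_V(t,\phi)$ and $|\phi|\le1$. Then
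\[
 \big(\phi,\rho[u,V](t)-\rho[u^\flat,V](t)\big)=\sum_{\ell\le\ell_*}\operatorname{Re}\langle u+u^\flat,AP_{S'_\ell}u\rangle.
\]
In the $\ell$th term, the part of $u+u^\flat$ in $S_\ell$ contributes $\tr\big((g_\ell g_\ell^*-g_\ell''(g_\ell'')^*)\,a_\ell(A)\big)$. The part outside $S_\ell$ meets only the terms $A^{(p)}$ with $p\ge d$. By \eqref{eq:tail}, it contributes at most
\[
 C\|u\|_{H^{-1}}\,|g_\ell|\sum_{p\ge d}(L+p)e^{-2p}\le Ce^{-d}.
\]
Next, $g_\ell g_\ell^*-I-\Gamma_\ell$ is orthogonal to $\mathbb V_\ell$. By Lemma~\ref{lem:lowdim}, its inner product with $a_\ell(A)$ is at most $CL^3e^{-d}$. Summing over $\ell$, we obtain \eqref{eq:replace} with
\[
 b[u^\flat,V](t,\phi)=(\phi,\rho[u^\flat,V](t))+\sum_{\ell\le\ell_*}\tr\big((I-g_\ell''(g_\ell'')^*)\,a_\ell(A)\big).\qedhere
\]
\end{proof}

Let $\lambda=\sum_i\phi^i\delta_{t_i}$ be a finitely supported $\cV$-valued measure on $[0,T]$. We put
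\[
 A_V[\lambda]=\sum_iA_V(t_i,\phi^i),\qquad
 \lambda_j(\xi)=\sum_i\widehat{\phi^i}(j)\,e^{it_i\xi},\qquad
 \|\lambda\|^2=\sum_{j\in\cJ}\int_\R|\lambda_j(\xi)|^2\langle\xi\rangle^{-4}d\xi.
\]
This is the $H^{-2}(\R)$ norm. Hence $\lambda$ acts on $H^2(0,T)$ with norm at most $C\|\lambda\|$, uniformly in $T\ge1$.

\begin{lemma}[Non-degeneracy]\label{lem:nondeg}
For every admissible $V$ and every such $\lambda$,
\[
 \sum_{\ell\ge0}\|a_\ell(A_V[\lambda])\|_\HS^2\ge cN^{-3\eps}\|\lambda\|^2.
\]
\end{lemma}

\begin{proof}
We first treat $V=0$, and then perturb.

\step{1. The Free Flow}
The $(k+j,k)$ entry of $A_0[\lambda]$ is $\lambda_j(\Omega_j(k))$. Let $Q\subset\R^2$ be the square of side $L/100$ concentric with $S$, with sides parallel to $j$ and $j^\perp$. Every lattice point $k$ within distance $1$ of $Q$ has $k,k+j\in S$.

For $|\xi|\le CL^\eps$, we have $|\lambda_j(\xi)|\le CT^{1/2}L^{2\eps}\|\lambda\|$ and $|\lambda_j'(\xi)|\le CT^{3/2}L^{2\eps}\|\lambda\|$. Also $|\nabla\Omega_j|\le CL^{\eps-1}$ near $Q$. Comparing the sum over $k$ with an integral gives
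\[
 \|a_\ell(A_0[\lambda])\|_\HS^2\ge cL^{-2-2\eps}\int_Q|\lambda_j(\Omega_j(k))|^2\,dk-CT^2L^{3\eps-1}\|\lambda\|^2.
\]
On $Q$ we have $\Omega_j(k)=\alpha\langle k\rangle^{\eps-1}k\cdot j+O(L^{\eps-1})$. So, along each segment crossing $Q$ parallel to $j$, the function $\Omega_j$ covers $[-cL^\eps,cL^\eps]$ with derivative at most $CL^{\eps-1}$. The first term is therefore at least
\[
 cL^{-3\eps}\int_{|\xi|\le cL^\eps}|\lambda_j(\xi)|^2\,d\xi.
\]
Given $j\in\cJ$ and $\xi\in\R$, the first $\ell$ with $j(\ell)=j$ and $cL_\ell^\eps\ge|\xi|$ has $L_\ell^\eps\le CN^\eps\langle\xi\rangle$. Summing over $\ell$,
\[
 \sum_\ell\|a_\ell(A_0[\lambda])\|_\HS^2\ge\big(cN^{-3\eps}-CT^2N^{3\eps-1}\big)\|\lambda\|^2.
\]

\step{2. The Effect of the Potential}
Let $|\phi|\le1$, $U=U_V(t)$ and $R(t)=A_V(t,\phi)-\phi_t$. Put $B^{(p)}=\partial_t^p\phi_t|_{t=0}$. As $V(t)$ commutes with $\phi$,
\[
 R'=U^*B^{(1)}U-B^{(1)}_t,\qquad R''=U^*B^{(2)}U-B^{(2)}_t+U^*\,i[V(t),B^{(1)}]\,U.
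\]
By Lemma~\ref{lem:linear}, $\|U_V(s)P_S\|_{L^2\to H^{-1/2}}\le CTL^{-1/2}$. With \eqref{eq:duhamel} and \eqref{eq:comm}, this shows that $RP_S$, $R'P_S$ and $R''P_S$ have norm at most $CT^4L^{-1/2}$. By \eqref{eq:al}, the map $t\mapsto a_\ell(R(t))$ has norm at most $CT^{9/2}L^{-1/2}$ in $H^2(0,T;\HH_\ell)$. Hence
\[
 \sum_\ell\|a_\ell(A_V[\lambda]-A_0[\lambda])\|_\HS^2\le CT^9N^{-1}\|\lambda\|^2.
\]
By \eqref{eq:scales}, this and the error in Step 1 are $o(N^{-3\eps})\|\lambda\|^2$.
\end{proof}

\subsection{Comparison of the Forced and Unforced Flows}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Let $V^\sigma$ solve \eqref{eq:fixed} with $\zeta=\zeta^\sigma$, so that $\sigma=0$ is the unforced case. All limits below are uniform in $\eta\le n^{-1/2}$.

\step{1. A Good Event}
By Lemma~\ref{lem:stab} and Propositions~\ref{prop:enh} and~\ref{prop:flow}, $\sup_{[0,1]}|V^0|\in L^2(\mu)$. By stationarity and Proposition~\ref{prop:enh}, the event
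\[
 \sup_{[0,T]}|V^0|\le T,\qquad Y_T\le T
\]
has probability tending to one under $\mu$, and hence under $\gamma$.

By equicontinuity, we can choose a deterministic mesh $h=h(n)>0$ with the following property. With probability at least $1-1/n$, the paths $\rho[u,V]$ with $V$ admissible, and the paths $\zeta^\sigma$ with $\sigma\in\{\pm1\}^n$, oscillate by at most $e^{-d_0/2}$ on subintervals of $[0,T]$ of length $h$. Put $t_i=ih$.

The measures $\lambda$ supported on this grid form a finite dimensional space. So, by \eqref{eq:al}, we can choose $\ell_*$ so large that Lemma~\ref{lem:nondeg} holds for them with the sum restricted to $\ell\le\ell_*$ and $c$ replaced by $c/2$. We apply Proposition~\ref{prop:replace} with this $\ell_*$. Let $\mathcal G$ be the intersection of the two events above with \eqref{eq:replace}. Then $\PP(\mathcal G)\to1$.

\step{2. The Gaussian Scheme}
Let $\pi$ be the nearest point projection of $\cV$ onto the ball of radius $2T$. Define a step function $y^\sigma$, constant on each $[t_i,t_{i+1})$, by
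\begin{equation}\label{eq:scheme}
 y^\sigma(t_i)=\sW\widetilde\rho[\pi y^\sigma](t_i)+\zeta^\sigma(t_i).
\end{equation}
The right side depends only on earlier values of $y^\sigma$. Given $u^\flat$, and in an orthonormal basis of $\cV$, this is a recursion of the form in Lemma~\ref{lem:adaptive}. For $\lambda=\sum_i\phi^i\delta_{t_i}$ and $\sigma\in\R^n$,
\[
 \Big|\sum_i(\phi^i,\zeta^\sigma(t_i))\Big|\le C\|\lambda\|\,\|\zeta^\sigma\|_{H^2}\le C\eta|\sigma|\,\|\lambda\|.
\]
The coefficient of $\Gamma$ in the same linear combination is $(a_\ell(A_{\pi y}[\sW\lambda]))_{\ell\le\ell_*}$. Its squared norm is at least $cN^{-3\eps}\|\lambda\|^2$, for every $y$. Thus Lemma~\ref{lem:adaptive} applies with $\kappa=C\eta^2N^{3\eps}$, and
\[
 n\kappa^2\le Cn^{-1}N^{6\eps}\le CN^{-\eps}\to0.
\]
We conclude that, for $\sigma$ uniform on $\{\pm1\}^n$,
\begin{equation}\label{eq:TV}
 d_{\rm TV}\big({\rm Law}(u^\flat,y^\sigma),\,{\rm Law}(u^\flat,y^0)\big)\to0.
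\end{equation}

\step{3. Return to the Equation}
Let $\sigma\in\{\pm1\}^n\cup\{0\}$. On $\mathcal G$,
\[
 \sup_{[0,T]}\big|y^\sigma-\sW\rho[u,\pi y^\sigma]-\zeta^\sigma\big|\le Ce^{-d_0/2}.
\]
Up to the first time at which $|V^\sigma|=2T$, we have $|\pi y^\sigma-V^\sigma|\le|y^\sigma-V^\sigma|$. Lemma~\ref{lem:stab}, with $\Lambda=2T^{3/2}$, and \eqref{eq:scales} then give
\begin{equation}\label{eq:shadow}
 |y^\sigma-V^\sigma|\le e^{CT^4}e^{-d_0/2}\le e^{-d_0/4}.
\end{equation}
For $\sigma=0$ this holds on all of $[0,T]$, so $\sup|y^0|\le T+1$ on $\mathcal G$. By \eqref{eq:TV}, $\sup|y^\sigma|\le T+1$ with probability tending to one for random $\sigma$ as well. On that event and $\mathcal G$, the bound \eqref{eq:shadow} prevents $|V^\sigma|$ from reaching $2T$, and so it again holds on $[0,T]$.

In both cases, Lemma~\ref{lem:linear} and Duhamel's formula show that, with probability tending to one,
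\[
 \sup_{t\le T}\big\|\Phi_t^{\zeta^\sigma}u-U_{\pi y^\sigma}(t)P_{N/2}u\big\|_{H^{-1}}
 \le C\big(T^2N^{-1/2}+T^5e^{-d_0/4}\big)Y_T^{1/2}\to0.
\]
Moreover, $P_{N/2}u=P_{N/2}u^\flat$ tends to $u$ in $H^{-1}$, and the bounded density $d\mu/d\gamma$ is the $L^1$ limit of its conditional expectations given $P_{N/2}u$. Therefore
\[
 \frac{d\mu}{d\gamma}(u)\,\Theta(u,\Phi_t^{\zeta^\sigma}u)
\]
is within $o(1)$ in $L^1$, uniformly in $t\le T$, of a uniformly bounded function of $(u^\flat,y^\sigma)$. It is the same function in the forced and unforced cases, and the theorem follows from \eqref{eq:TV}.
\end{proof}

\section{Absence of Almost Periodic Motion}

When $W=0$, every solution in $H^{-1/2}$ is almost periodic. Under the Gibbs measure, this behaviour does not survive any interaction satisfying \eqref{eq:W}.

\begin{theorem}\label{thm:dense}
Under the hypotheses of Theorem~\ref{thm:main}, for $\mu$-almost every $u$ and every $m$, the set $\{P_m\Phi_tu:t\ge0\}$ is dense in the range of $P_m$. In particular, every Fourier coefficient is unbounded in time, and the almost periodic solutions form a $\mu$-null set.
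\end{theorem}

\begin{proof}
Letting $n\to\infty$ in \eqref{eq:char}, the characteristic function of $\cM-\cM_m$ under $\gamma$ is bounded by $C\exp(-c|\xi|^{2/\alpha})$. Its density is therefore real analytic, and so positive almost everywhere. Hence $(P_mu,\cM)$ has an almost everywhere positive density under $\gamma$, and also under $\mu$. It follows that $\mu(P_mu\in O\mid\cM)>0$ almost surely, for every nonempty open set $O$. We conclude by applying \eqref{eq:birkhoff} to the indicators of a countable base of such sets.
\end{proof}

\end{document}
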